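# Counterexamples to the relative strong Novikov conjecture, and aspherical manifolds of finite K-area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the relative Novikov conjecture of Chang, Weinberger and Yu. The maximal relative assembly map is not rationally injective, even for an aspherical 2-complex in the 5-torus. The complement of this complex has zero relative index. Nevertheless it carries no complete metric of uniformly positive scalar curvature, even after Bott stabilization. The missing obstruction comes from a general theorem that lifts higher indices to $\ell^1$ group algebras. We also construct closed aspherical manifolds of finite K-area, which answers negatively a question on almost flat bundles going back to Gromov.

## 1. Introduction

Groups are countable and discrete. We write $C^*G$ for the **maximal** group C\*-algebra and $\nu_G\colon K_*(BG)\to K_*(C^*G)$ for the assembly map.

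### 1.1. The relative Novikov conjecture

For a homomorphism $\phi\colon\Lambda\to\Gamma$, Chang, Weinberger and Yu [CWY] defined a relative assembly map
$$\mu^\phi\colon K_*(B\Gamma,B\Lambda)\to K_*(C^*(\Gamma,\Lambda)),$$
where $C^*(\Gamma,\Lambda)$ is a suspension of the mapping cone of $C^*\Lambda\to C^*\Gamma$. There are real and complex versions. Their *relative Novikov conjecture* asserts that $\mu^\phi$ is injective for every compact aspherical pair. Kubota [Ku1] proved that three definitions of $\mu^\phi$ agree.

The best previous results are as follows.

- Kubota [Ku1, §6] proved rational injectivity when $\Gamma$ has a $\gamma$-element, $\ker\phi$ is torsion-free, and preimages of finite subgroups satisfy $\gamma=1$.
- Deng, Tian, Xie and Yu [DTXY] proved injectivity under geometric conditions on $\Gamma$ and $\ker\phi$. They record the general case as open.
- Tian, Xie and Yu [TXY] proved injectivity for all pairs of coarsely embeddable groups, after replacing $C^*(\Gamma,\Lambda)$ by a different algebra.

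The recent counterexample [OA1] concerns the reduced assembly map, and its class survives in the maximal algebra by [HS]. The counterexample [OA2] concerns coarse assembly for metric spaces. Neither settles the relative conjecture.

**Theorem A.** *The relative Novikov conjecture is false, in both real and complex K-theory.*

1. *Let $\Gamma$ be finitely presented, with $H_k(\Gamma;\mathbb Q)\neq0$ for some $k\ge3$. There are a torsion-free hyperbolic group $\Lambda$, with a finite 2-dimensional classifying space, and a surjection $\phi\colon\Lambda\to\Gamma$ such that $\mu^\phi$ is not rationally injective.*
2. *For every $n\geq5$ there is an aspherical 2-complex $K\subset T^n$, with torsion-free hyperbolic fundamental group $\Lambda$, with the following property. The complement $M_n$ of an open regular neighbourhood of $K$ has $\pi_1M_n=\mathbb Z^n$ and $\pi_1\partial M_n=\Lambda$. Its fundamental class is nonzero in $H_n(B\mathbb Z^n,B\Lambda;\mathbb Q)$, but its relative higher index is zero.*

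### 1.2. Positive scalar curvature

The relative index was designed to obstruct positive scalar curvature. We show that in these examples the obstruction survives although the relative index vanishes.

Let $Z$ be a complete even-dimensional spin manifold whose scalar curvature is uniformly positive outside a compact set. A Galois $\Lambda$-cover of $Z$ determines an index $\operatorname{ind}_\Lambda(Z)\in K_0(C^*\Lambda)$ [Bu].

**Theorem B.** *The class $\operatorname{ind}_\Lambda(Z)$ always lies in the image of $K_0(\ell^1\Lambda)$.*

Wang, Xie and Yu [WXY] proved such a lifting for the reduced index and cylindrical ends. They assumed that the scalar curvature is large compared with the growth rate of $\Lambda$. Theorem B needs neither largeness nor bounded geometry.

For a compact spin manifold $M$ with a map $f\colon(M,\partial M)\to(B\Gamma,B\Lambda)$, put
$$\widehat A(M,f)=f_*\big(\widehat A(TM)\cap[M,\partial M]\big)\in H_*(B\Gamma,B\Lambda;\mathbb Q).$$

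**Theorem C.** *Let $\phi\colon\Lambda\to\Gamma$ be any homomorphism. Suppose that*

- *(i) $\nu_\Lambda$ and $\nu_\Gamma$ are rationally injective;*
- *(ii) the image of $K_*(\ell^1\Lambda)$ in $K_*(C^*\Lambda)$ is rationally contained in the image of $\nu_\Lambda$.*

*If the interior of $M$ has a complete metric of uniformly positive scalar curvature, then $\widehat A(M,f)=0$.*

There is no condition on $\ker\phi$. Condition (i) holds for coarsely embeddable groups [STY]. Condition (ii) holds for torsion-free groups satisfying the Bost conjecture, which include torsion-free hyperbolic groups and torsion-free lattices in semisimple Lie groups [La, MY]. For *closed* manifolds, the vanishing was recently proved for all groups [MWXYZ2], following a result on simplicial norms [MWXYZ1].

Let $\mathrm{Bt}$ be a Bott manifold: a closed simply connected spin 8-manifold with $\widehat A$-genus 1.

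**Corollary D.** *For $n\ge5$ and $k\geq0$, the interior of $M_n\times\mathrm{Bt}^k$ has no complete metric of uniformly positive scalar curvature. In particular, $M_n\times\mathrm{Bt}^k$ has no collared metric of positive scalar curvature.*

Thus the relative Gromov–Lawson–Rosenberg conjecture of [CWY] fails even stably, for a pair of groups that both satisfy the Baum–Connes conjecture.

### 1.3. Almost flat bundles

A closed oriented even-dimensional Riemannian manifold has *finite K-area* if there is $\delta>0$ such that every finite-rank Hermitian bundle with a connection of curvature less than $\delta$, in operator norm, has vanishing Chern numbers. A K-theory class is *almost flat* if it is a difference of bundles of arbitrarily small curvature.

For finite $BG$, do almost flat classes span $K^0(BG)\otimes\mathbb Q$? In particular, does every closed oriented aspherical manifold of even dimension have infinite K-area? These questions go back to [CGM] and [Gr, §4], and motivate Kubota's series.

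Positive answers are known for nonpositively curved manifolds with residually finite fundamental group [Gr]. They are also known for groups with a $\gamma$-element that are residually amenable [Ku2] or quasidiagonal [Dad]. See [Wi] for recent refinements.

**Theorem E.** *In every sufficiently large even dimension there is a closed oriented smooth aspherical manifold $X$ of finite K-area. In particular, almost flat classes do not span $K^0(B\pi_1X)\otimes\mathbb Q$.*

Our results do not decide the maximal strong Novikov conjecture for a single group. They also do not contradict homotopy invariance of relative higher signatures.

### 1.4. Kazhdan projections

Both counterexamples use the following fact. Let $N$ have property (T), with finite generating set $S$, and put
$$\Delta_N=\sum_{s\in S}(1-s)^*(1-s).$$
Then $0$ is isolated in the spectrum of $\Delta_N\in C^*N$. Its spectral projection $p_N$ acts in every unitary representation as the projection onto the $N$-invariant vectors. It is a limit of real polynomials in $\Delta_N$, so it also belongs to the real group C\*-algebra.

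That Kazhdan projections obstruct *surjectivity* of assembly maps is classical; see [HLS]. It is noted in [TXY] that this blocks a five-lemma proof of the relative conjecture.

## 2. Proof of Theorem A

This section applies equally to $K$ and $KO$. The only property of $\mu^\phi$ we need is the following commutative diagram with exact rows [CWY; Ku1, §§2–4]:
$$
\begin{array}{ccccc}
K_*(B\Lambda)&\xrightarrow{\ \phi_*\ }&K_*(B\Gamma)&\xrightarrow{\ j\ }&K_*(B\Gamma,B\Lambda)\\
\downarrow{\scriptstyle\nu_\Lambda}&&\downarrow{\scriptstyle\nu_\Gamma}&&\downarrow{\scriptstyle\mu^\phi}\\
K_*(C^*\Lambda)&\xrightarrow{\ \phi_*\ }&K_*(C^*\Gamma)&\xrightarrow{\ \psi\ }&K_*(C^*(\Gamma,\Lambda)).
\end{array}
$$

**Proposition 2.1.** *Suppose $\phi$ is surjective and $N=\ker\phi$ has property (T). Then $\mu^\phi\circ j=0$. Hence the cokernel of $K_*(B\Lambda)\to K_*(B\Gamma)$ embeds in $\ker\mu^\phi$.*

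*Proof.* Since $N$ is normal, the $N$-invariant vectors of any representation of $\Lambda$ form a subrepresentation. So $p_N$ is central in $C^*\Lambda$. Also $np_N=p_N$ for $n\in N$.

Therefore $\phi(g)\mapsto gp_N$ is a well-defined unitary representation of $\Gamma$ in the corner $p_NC^*\Lambda$. By maximality it extends to a $*$-homomorphism $C^*\Gamma\to C^*\Lambda$. This is a right inverse to $\phi$, because $\phi(p_N)=1$.

So the lower map $\phi_*$ is surjective and $\psi=0$. It follows that $\mu^\phi j=\psi\nu_\Gamma=0$. ∎

*Proof of Theorem A.* Ollivier and Wise [OW, Theorem 1.1] show that every finitely presented group $\Gamma$ fits into an extension
$$1\to N\to\Lambda\to\Gamma\to1,$$
where $N$ has property (T) and $\Lambda$ has a finite graphical $1/6$ small cancellation presentation. Such a group $\Lambda$ is torsion-free and hyperbolic, and has a finite 2-dimensional classifying space $K$ [Ol].

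We have $H_k(\Lambda;\mathbb Q)=0$ for $k\ge3$. By the Chern character, the cokernel in Proposition 2.1 rationally contains $\bigoplus_{k\geq3}H_k(\Gamma;\mathbb Q)$. This proves (1).

For (2), take $\Gamma=\mathbb Z^n$ and take $K$ to be simplicial. Since $n\geq5$, the map $K\to T^n$ inducing $\phi$ is homotopic to a piecewise linear embedding. Let $U$ be a closed smooth regular neighbourhood of $K$, and put $M_n=T^n\setminus\operatorname{int}U$.

As $K$ has codimension at least three, general position shows that $\partial M_n$ is connected, $\pi_1\partial M_n\cong\Lambda$, and $\pi_1M_n\cong\mathbb Z^n$. The pair $(T^n,U)$ is a model for $(B\Gamma,B\Lambda)$, and the inclusion of $(M_n,\partial M_n)$ is the classifying map.

By excision, this inclusion sends the fundamental class to $j[T^n]$, in ordinary homology as well as in $K$- and $KO$-homology. The class is nonzero in rational homology because $H_n(U;\mathbb Q)=0$. Its index is zero by Proposition 2.1. ∎

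**Example 2.2 (a linear counterexample).** Give $V=\mathbb Z^4\oplus\mathbb Z^6$ the standard symplectic form $\omega=\omega_1+\omega_2$. Let $H=V\times\mathbb Z$, with product
$$(v,a)(w,b)=(v+w,\ a+b+\omega(v,w)).$$
Let $\Sigma<Sp_4(\mathbb Z)$ be torsion-free of finite index, acting on the summand $\mathbb Z^4$. Put $\Lambda=H\rtimes\Sigma$, and let $\phi\colon\Lambda\to\mathbb Z^6$ be the projection.

The kernel of $\phi$ is a central extension of the Kazhdan group $\mathbb Z^4\rtimes\Sigma$ and has finite abelianization. So it has property (T) [BHV, Theorem 1.7.11].

The $\omega_i$ define closed forms on the flat torus bundle $B(V\rtimes\Sigma)$, and $\omega_1^3=0$. The Euler class of the central extension $\Lambda\to V\rtimes\Sigma$ is a nonzero multiple of $\omega_1+\omega_2$. Hence $\omega_2^3=-\omega_1^3=0$ in $H^6(\Lambda;\mathbb R)$. Since $\omega_2^3$ generates $H^6(\mathbb Z^6;\mathbb R)$, the class $j[T^6]$ has infinite order. It lies in $\ker\mu^\phi$ by Proposition 2.1.

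## 3. Proof of Theorem B

Let $A=C^*\Lambda$, let $\pi\colon\widetilde Z\to Z$ be the cover, and let $S$ be the spinor bundle. Write $\varepsilon$ for its grading and $\varepsilon_\pm=(1\pm\varepsilon)/2$. Let $E$ be the Hilbert $A$-module obtained by completing $C_c^\infty(\widetilde Z,S)$ in the inner product
$$\langle u,v\rangle=\sum_{\gamma\in\Lambda}(u,\gamma v)_{L^2}\,\gamma. \tag{1}$$

We use these standard facts [Bu, HPS]. The closure $D$ of the Dirac operator on $E$ is regular and self-adjoint. With $T=(1+D^2)^{-1/2}$, the operator $Tf$ is $A$-compact for every $f\in C_c(Z)$. The class $\operatorname{ind}_\Lambda(Z)$ is the $A$-Fredholm index of $DT\colon E^+\to E^-$.

We first represent the index by an idempotent that is nontrivial only over a compact part of $Z$. We then show that this idempotent is $\ell^1$.

### Step 1. An invertible perturbation

There are a real function $\sigma\in C_c^\infty(Z)$ and a constant $c>0$ such that $\rho=\sigma^2$ satisfies
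$$\tfrac14\operatorname{Sc}+\rho^2-|d\rho|\ge c.$$
To obtain this, take $\sigma$ to be a large constant near the exceptional compact set, and let it decrease very slowly to zero. Completeness makes this possible.

Put $L=D+\varepsilon\rho$. The Lichnerowicz formula gives
$$L^2=\nabla^*\nabla+\mathcal V,\qquad \mathcal V=\tfrac14\operatorname{Sc}+\rho^2-\varepsilon\,\mathrm{cl}(d\rho)\ \ge c, \tag{2}$$
where $\mathrm{cl}$ is Clifford multiplication. So the regular self-adjoint operator $L$ is invertible.

The bounded operator $F=(LT)^*=DT+T\varepsilon\rho$ is then invertible, and $L^{-1}=F^{-1}T$. In particular, $L^{-1}f$ is compact for $f\in C_c(Z)$.

### Step 2. A localized formula for the index

From $\varepsilon L+L\varepsilon=2\rho$ we obtain
$$\varepsilon_+L^{-1}+L^{-1}\varepsilon_+=L^{-1}+L^{-1}\rho L^{-1}.$$
It follows that $\varepsilon_+-bL^{-1}a$ is idempotent whenever $a$ and $b$ are even operators with $ab=\rho$. Two examples are
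$$q_0=\varepsilon_+-L^{-1}\rho,\qquad q_1=\varepsilon_+-\sigma L^{-1}\sigma.$$
Both differ from $\varepsilon_+$ by compact operators.

On $E\oplus E$, take
$$a=(\rho\cos\theta,\ \sigma\sin\theta),\qquad b=(\cos\theta,\ \sigma\sin\theta)^{\mathsf T},\qquad 0\le\theta\le\pi/2.$$
This joins $q_0\oplus\varepsilon_+$ to $\varepsilon_+\oplus q_1$ through idempotents that are compact perturbations of $\varepsilon_+\oplus\varepsilon_+$. Hence the difference classes $[\varepsilon_+]-[q_0]$ and $[\varepsilon_+]-[q_1]$ agree in $K_0(A)$.

The first of these is the Fredholm index of $q_0\colon E^+\to q_0E$. We compute
$$Fq_0=DT\varepsilon_+-T\rho\,\varepsilon_-=\varepsilon_-F.$$
So $F$ identifies $q_0E$ with $E^-$, and turns this Fredholm operator into $DT\colon E^+\to E^-$. Therefore
$$\operatorname{ind}_\Lambda(Z)=[\varepsilon_+]-[\varepsilon_+-k],\qquad k=\sigma L^{-1}\sigma. \tag{3}$$

Choose a relatively compact Borel fundamental domain $\Omega$ for $\pi^{-1}(\operatorname{supp}\sigma)$, and put $\mathcal H=L^2(\Omega,S)$. If $\chi$ is the indicator function of $\operatorname{supp}\sigma$, then $\chi E\cong\mathcal H\otimes A$ and $k\in\mathcal K(\mathcal H)\otimes A$.

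It suffices to prove that
$$k\in\ell^1(\Lambda,\mathcal K(\mathcal H)). \tag{4}$$
Indeed, $\varepsilon_+$ is a multiplier of this Banach algebra, so (3) then defines a class in its $K_0$-group. The algebra is the closure of an increasing union of matrix algebras over $\ell^1\Lambda$, so that group is $K_0(\ell^1\Lambda)$.

### Step 3. The Fourier coefficients of $k$ are summable

Let $\widetilde L$ be the operator induced by $L$ on $L^2(\widetilde Z,S)$, and put $R=\widetilde L^{-2}$. Let $\Delta\geq0$ be the scalar Laplacian of $\widetilde Z$. By (2), the classical Kato–Simon domination inequality [Gü, Chapter VII] gives
$$|e^{-t\widetilde L^2}v|\le e^{-ct}e^{-t\Delta}|v|$$
pointwise. Integrating in $t$ gives
$$|Rv|\le(\Delta+c)^{-1}|v|. \tag{5}$$
The scalar heat semigroup is a contraction on $L^1$ and on $L^\infty$. So $(\Delta+c)^{-1}$ has norm at most $1/c$ on both spaces.

Let $r(x,y)$ be the Schwartz kernel of $R$. Off the diagonal it is annihilated by $L^2$ acting in $x$, and by the transpose of $L^2$ acting in $y$. The sum of these two operators is elliptic on $\widetilde Z\times\widetilde Z$, so $r$ is smooth off the diagonal. Applying (5) to approximate delta sections and using Fatou's lemma, we get
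$$\sup_y\int_{x\ne y}|r(x,y)|\,dx<\infty. \tag{6}$$

Let $O$ be a relatively compact open neighbourhood of $\overline\Omega$. For all but finitely many $\gamma$ we have $\gamma O\cap O=\emptyset$. For these $\gamma$, interior elliptic estimates give
$$\sup_{\gamma\Omega\times\Omega}|L_xr|\le C\int_{\gamma O\times O}|r|.$$
The constant $C$ is independent of $\gamma$, because the elliptic operator is invariant under $\Lambda\times\Lambda$. The sets $\gamma O$ have bounded overlap, so the right-hand sides are summable by (6).

The kernel of $\widetilde L^{-1}$ is $L_xr$. Hence the Fourier coefficients $k_\gamma\in\mathcal K(\mathcal H)$ of $k$ satisfy $\sum_\gamma\|k_\gamma\|<\infty$.

### Step 4. The element $k$ equals its Fourier series

This step is necessary because Fourier coefficients do not determine elements of a maximal group C\*-algebra. For instance, all Fourier coefficients of the Kazhdan projection of an infinite group vanish.

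For a measurable section $u$ on $\widetilde Z$, put $u^\flat(z)=\sum_{\pi(x)=z}|u(x)|$. Let $\mathcal X$ be the space of sections with $u^\flat\in L^2(Z)$, normed by $\|u^\flat\|_2$. Compactly supported smooth sections are dense in $\mathcal X$, and
$$\sum_\gamma|(u,\gamma v)_{L^2}|\le\int_Zu^\flat v^\flat.$$
Thus $\mathcal X$ maps contractively to $E$. Inner products of its elements are given by (1) and lie in $\ell^1\Lambda$.

Take $v\in C_c^\infty(\widetilde Z,S)$ and put $u=\widetilde L^{-1}v=R(Lv)$. By (5),
$$\|u^\flat\|_1\le c^{-1}\|Lv\|_1,\qquad u^\flat\circ\pi\le(\Delta+c)^{-1}\big((Lv)^\flat\circ\pi\big)\le c^{-1}\|(Lv)^\flat\|_\infty.$$
So $u^\flat\in L^1\cap L^\infty$, and $u\in\mathcal X$.

Formula (1) gives $\langle Lw,u\rangle=\langle w,v\rangle$ for all $w\in C_c^\infty(\widetilde Z,S)$. These $w$ form a core for the self-adjoint operator $L$, so $u=L^{-1}v$ **in $E$**. In particular,
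$$\langle w,L^{-1}v\rangle\in\ell^1\Lambda\qquad\text{for all }v,w\in C_c^\infty(\widetilde Z,S). \tag{7}$$

Let $k'=\sum_\gamma k_\gamma\otimes\gamma$, which converges by Step 3. By (7), applied to $\sigma v$ and $\sigma w$, the element $\langle\chi w,(k-k')\chi v\rangle$ lies in $\ell^1\Lambda$. Its Fourier coefficients vanish, so it is zero. The vectors $\chi v$ are dense in $\chi E$, so $k=k'$. This proves (4) and Theorem B. ∎

## 4. Proofs of Theorem C and Corollary D

Call a compact spin manifold *positive* if its interior has a complete metric of uniformly positive scalar curvature. Let $M$ be positive, of dimension $n$. We suppress reference maps from the notation.

**Reduction to even dimension.** If $n$ is odd, replace $(M,\Gamma,\Lambda)$ by $(M\times S^1,\Gamma\times\mathbb Z,\Lambda\times\mathbb Z)$. Condition (i) persists, because $\nu_{G\times\mathbb Z}$ is the direct sum of $\nu_G$ and its degree shift. Condition (ii) also persists, because
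$$\ell^1(\Lambda\times\mathbb Z)\to C^*(\Lambda\times\mathbb Z)=C(S^1,C^*\Lambda)$$
factors through $C(S^1,\ell^1\Lambda)$. So assume that $n$ is even.

**The boundary.** Zeidler's theorem [Ze] says that if a closed spin manifold $Y$ has nonzero maximal Rosenberg index, then metrics on $Y\times[0,1]$ with $\operatorname{Sc}\geq\kappa>0$ have width at most $C/\sqrt\kappa$.

For each component $Y$ of $\partial M$, the corresponding end of the complete interior contains such bands of arbitrarily large width. So the index of $\partial M$ vanishes. By (i),
$$\widehat A(\partial M)=0\quad\text{in }H_*(B\Lambda;\mathbb Q). \tag{8}$$

**Reduction to a null-bordant boundary.** Recall that
$$\Omega_*^{\rm spin}\otimes\mathbb Q=\mathbb Q[K3,\mathbb HP^2,\mathbb HP^3,\dots].$$
The rational spin bordism of any pair is $H_*(-;\mathbb Q)\otimes\Omega_*^{\rm spin}$, compatibly with boundary maps. Under this identification, $\widehat A$ is the identity tensored with the $\widehat A$-genus.

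Write $[M]=x+y$, where
$$x\in H_*(B\Gamma,B\Lambda;\mathbb Q)\otimes\mathbb Q[K3],\qquad y=\sum_{i\ge2}y_i\cdot[\mathbb HP^i].$$
Then $\widehat A(y)=0$ and $\widehat A(\partial y)=0$. The product of any compact spin manifold with $\mathbb HP^i$ is positive: give the first factor cylindrical ends and shrink the second. Hence a positive integer multiple of $x=[M]-y$ is represented by a positive manifold.

Since $\widehat A(K3)\ne0$, the map $\widehat A$ is injective on each homogeneous part of $H_*(B\Lambda;\mathbb Q)\otimes\mathbb Q[K3]$. So (8) gives $\partial x=0$.

Replace $M$ by a positive representative of a suitable multiple of $x$. This multiplies $\widehat A(M)$ by a nonzero integer. We may now assume that $\partial M=\partial W$ for a compact spin manifold $W$ over $B\Lambda$.

**The index argument.** Form the closed manifold $P=M\cup(-W)$ over $B\Gamma$. Form a complete manifold $Z$ over $B\Lambda$ by attaching to $W$ the ends of the interior of $M$, with their given metric.

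Bunke's relative index theorem [Bu, Theorem 1.2] says that cutting and pasting along a compact hypersurface preserves the sum of the indices. Apply it to the interior of $M$ and the double of $W$. Both have index zero, the first by Lichnerowicz and the second by bordism invariance. The resulting manifolds are $P$ and $Z$, so
$$\nu_\Gamma[P]=-\phi_*\operatorname{ind}_\Lambda(Z).$$

By Theorem B and (ii), we have $\operatorname{ind}_\Lambda(Z)=\nu_\Lambda(z)$ rationally, for some $z\in K_0(B\Lambda)\otimes\mathbb Q$. Naturality and (i) give $[P]=-\phi_*z$ rationally.

Applying the Chern character shows that $\widehat A(P)$ comes from $H_*(B\Lambda;\mathbb Q)$. Its image in $H_*(B\Gamma,B\Lambda;\mathbb Q)$ is therefore zero. That image is $\widehat A(M)$. ∎

*Proof of Corollary D.* The pair $(\mathbb Z^n,\Lambda)$ of Theorem A satisfies (i) and (ii). The manifold $M_n$ is parallelizable, so
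$$\widehat A(M_n\times\mathrm{Bt}^k)=j[T^n]\neq0.$$
Theorem C shows that $M_n\times\mathrm{Bt}^k$ is not positive. A collared metric of positive scalar curvature would make it positive, by attaching a cylinder. ∎

## 5. Proof of Theorem E

For a sequence of positive integers $d_k$, put
$$\mathcal Q=\prod_kM_{d_k}(\mathbb C)\Big/\bigoplus_kM_{d_k}(\mathbb C).$$
An *asymptotic representation* of a group $G$ is a homomorphism $\pi\colon G\to U(\mathcal Q)$ for some such sequence. We write $\pi_k(g)$ for unitary lifts of $\pi(g)$.

Call $g\in G$ *invisible* if every asymptotic representation kills it. The invisible elements form a normal subgroup, and homomorphisms send invisible elements to invisible elements. We will construct an aspherical circle bundle whose fibre is invisible.

### 5.1. A group with no asymptotic representations

**Proposition 5.1.** *There is a nontrivial group $Q$ with a finite classifying space, all of whose elements are invisible.*

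No novelty is claimed for the method behind this proposition. I credit the following 2026 works from memory. Compressing a Kazhdan subgroup comes from OpenAI's non-sofic group and work of Kun and Thom. The operator-norm argument comes from Eckhardt's work on non-MF groups. The use of small cancellation follows Fournier-Facio's torsion-free non-sofic group. The proof below does not depend on those papers.

*Proof.* **Step 1. An element that is trivial in Hilbert–Schmidt norm.** Let $H=\mathbb Z^3\rtimes\Sigma$, where $\Sigma<SL_3(\mathbb Z)$ is torsion-free of finite index. The group $H$ has property (T) and a finite classifying space. Define $\theta(v,g)=(2v,g)$, and form the double HNN extension
$$G=\langle H,t,s\mid tht^{-1}=\theta(h),\ shs^{-1}=h\quad(h\in H)\rangle.$$
It also has a finite classifying space. Choose $h_0\in H\setminus\theta(H)$. By Britton's lemma, $w=[s,t^{-1}h_0t]$ is nontrivial.

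We claim that every asymptotic representation of $G$ satisfies
$$\|\pi_k(w)-1\|_2\to0, \tag{9}$$
where $\|\cdot\|_2$ is the normalized Hilbert–Schmidt norm.

Let $\mathcal H_k=(M_{d_k}(\mathbb C),\|\cdot\|_2)$. For unitaries $u,v$ we have $\|\operatorname{Ad}u-\operatorname{Ad}v\|\le2\|u-v\|$ on $\mathcal H_k$. So conjugation defines a $*$-homomorphism
$$\Pi\colon C^*G\to\prod_kB(\mathcal H_k)\Big/\bigoplus_kB(\mathcal H_k).$$
Put $p=\Pi(p_H)$ and $p'=\Pi(t^{-1}p_Ht)$. Since $H\subset t^{-1}Ht$, we have $p'\le p$.

The projections $p$ and $p'$ are unitarily conjugate. They therefore lift to projections $P_k$ and $P_k'$ of equal finite rank with $\|(1-P_k)P_k'\|\to0$. Equality of ranks forces $\|P_k-P_k'\|\to0$, so $p=p'$.

The target of $\Pi$ acts on every free ultraproduct of the Hilbert spaces $\mathcal H_k$. The vector $(\pi_k(s))_k$ is fixed by $H$, so it lies in the range of $p=p'$. It is therefore fixed by $t^{-1}h_0t$. This gives (9) along every free ultrafilter, which proves the claim.

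**Step 2. A Kazhdan group normally generated by $w$.** We use the following form of Osin's theorem [Os1, Theorem 2.4].

> Let $G_0$ be finitely generated, torsion-free and hyperbolic relative to $G$, and let $J<G_0$ be suitable. Then $G_0$ has a torsion-free quotient onto which $J$ surjects and into which $G$ embeds. This quotient is hyperbolic relative to $G$ and is a suitable subgroup of itself.

In the torsion-free setting, *suitable* means noncyclic and containing a hyperbolic element [AMO, Proposition 3.4]. If the ambient group is suitable, then so is every nontrivial normal subgroup [Os2, Lemma 7.1].

Let $J$ be a torsion-free cocompact lattice in $Sp(2,1)$. It is hyperbolic and has property (T). Apply Osin's theorem to $J<G*J$. The resulting quotient has property (T) and contains $G$. Apply the theorem again, to the normal closure of $w$ in this quotient.

We obtain a torsion-free Kazhdan group $Q\supset G$ that is normally generated by $w$ and hyperbolic relative to $G$. A torsion-free group that is hyperbolic relative to a subgroup with a finite classifying space has a finite classifying space itself [Dah]. So $BQ$ can be taken finite.

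**Step 3. Passing to operator norm.** For any asymptotic representation of $Q$, the elements $g$ with $\|\pi_k(g)-1\|_2\to0$ form a normal subgroup. It contains $w$ by (9). Thus
$$\|\pi_k(g)-1\|_2\to0\quad\text{for every asymptotic representation and every }g\in Q. \tag{10}$$

Suppose some $\pi$ is nontrivial. Then $e=1-\pi(p_Q)$ is a nonzero projection commuting with $\pi(Q)$. Lift it to projections $e_k$, and pass to a subsequence on which $e_k\ne0$.

The map $\pi'(g)=e\pi(g)$ is an asymptotic representation in the matrix algebras $e_kM_{d_k}(\mathbb C)e_k$. The spectral gap gives $\pi'(\Delta_Q)\ge\lambda>0$. But (10), applied to $\pi'$, shows that the normalized traces of $\pi'(\Delta_Q)$ tend to zero. This is a contradiction. ∎

### 5.2. The manifold

Choose $1\ne a\in Q$; it has infinite order. Join $BQ$ to a torus $T^2$ by a cylinder that identifies $a$ with the first coordinate circle. The result is a finite aspherical complex $Y$ with
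$$\pi_1Y=Q*_{\langle a\rangle}\mathbb Z^2,\qquad \mathbb Z^2=\langle a,b\rangle.$$
Collapsing everything except the open 2-cell of the torus gives a map $Y\to S^2$. Let $\eta\in H^2(Y;\mathbb Z)$ be the pullback of a generator. It vanishes on $BQ$ and evaluates to $1$ on $T^2$.

Davis's reflection group trick [Dav, Chapter 11] provides, in every sufficiently large dimension, a closed oriented smooth aspherical manifold $X_0$ with a retraction $r\colon X_0\to Y$. Take $\dim X_0$ odd. Let $X\to X_0$ be the principal circle bundle with Euler class $r^*\eta$. Then $X$ is closed, oriented, aspherical and even-dimensional.

Let $z\in\pi_1X$ be the class of the fibre. The bundle is trivial over $BQ$, so $Q$ lifts to $\pi_1X$. The corresponding lift $\tilde a$ of $a$ is invisible by Proposition 5.1.

Over $T^2$ the bundle has Euler number one. So $[\tilde a,\tilde b]=z^{\pm1}$ for any lift $\tilde b$ of $b$. Since invisible elements form a normal subgroup, **$z$ is invisible**.

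### 5.3. Almost flat bundles descend

Fix a metric on $X$. We claim that every Hermitian bundle with sufficiently small curvature, of any finite rank, is pulled back from $X_0$.

Suppose not. Take bundles $V_k$ that are not pulled back and whose curvature norms $\delta_k$ tend to zero.

Holonomy around a loop bounding a disc of area $\mathcal A$ differs from the identity by at most $\mathcal A\delta_k$, independently of the rank. So holonomy along a fixed choice of loops defines an asymptotic representation of $\pi_1X$. Since $z$ is invisible, the holonomy around the fibre through the base point tends to the identity in norm.

Every fibre is joined to that one by an annulus of uniformly bounded area. So the convergence is uniform over all fibres.

Fix a large $k$. Let $\Phi_\tau$ be parallel transport in $V_k$ for time $\tau$ along the orbits of the action of $\mathbb R/\mathbb Z$. Then $h=\Phi_1$ is a unitary bundle automorphism with $\|h-1\|<1$. Its principal logarithm is smooth and commutes with every $\Phi_\tau$. Therefore
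$$\Psi_\tau=\Phi_\tau\exp(-\tau\log h)$$
is a flow with $\Psi_1=1$.

This flow is a circle action on $V_k$ covering the free action on $X$. Hence $V_k$ is the pullback of the bundle $V_k/S^1$ on $X_0$, a contradiction.

Since $\dim X_0<\dim X$, all Chern numbers of bundles pulled back from $X_0$ vanish. So $X$ has finite K-area. Likewise, every almost flat class has zero Chern character in top degree, so these classes do not span $K^0(X)\otimes\mathbb Q$. As $X=B\pi_1X$, Theorem E follows. ∎

The same argument applies to $X\times T^{2m}\to X_0\times T^{2m}$. So the K-area remains finite after stabilization by tori.

## References

- [AMO] G. Arzhantseva, A. Minasyan, D. Osin, *The SQ-universality and residual properties of relatively hyperbolic groups*, J. Algebra 315 (2007).
- [BHV] B. Bekka, P. de la Harpe, A. Valette, *Kazhdan's Property (T)*, Cambridge, 2008.
- [Bu] U. Bunke, *A K-theoretic relative index theorem and Callias-type Dirac operators*, Math. Ann. 303 (1995).
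- [CGM] A. Connes, M. Gromov, H. Moscovici, *Conjecture de Novikov et fibrés presque plats*, C. R. Acad. Sci. Paris 310 (1990).
- [CWY] S. Chang, S. Weinberger, G. Yu, *Positive scalar curvature and a new index theory for noncompact manifolds*, arXiv:1506.03859.
- [Dad] M. Dadarlat, *Obstructions to matricial stability of discrete groups and almost flat K-theory*, arXiv:2007.12655.
- [Dah] F. Dahmani, *Classifying spaces and boundaries for relatively hyperbolic groups*, Proc. London Math. Soc. 86 (2003).
- [Dav] M. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton, 2008.
- [DTXY] J. Deng, G. Tian, Z. Xie, G. Yu, *K-theory of relative group C\*-algebras and the relative Novikov conjecture*, arXiv:2110.10859.
- [Gr] M. Gromov, *Positive curvature, macroscopic dimension, spectral gaps and higher signatures*, Progr. Math. 132 (1996).
- [Gü] B. Güneysu, *Covariant Schrödinger Semigroups on Riemannian Manifolds*, Birkhäuser, 2017.
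- [HLS] N. Higson, V. Lafforgue, G. Skandalis, *Counterexamples to the Baum–Connes conjecture*, GAFA 12 (2002).
- [HPS] B. Hanke, D. Pape, T. Schick, *Codimension two index obstructions to positive scalar curvature*, Ann. Inst. Fourier 65 (2015).
- [HS] B. Hanke, T. Schick, *The strong Novikov conjecture for low degree cohomology*, arXiv:0705.2578.
- [Ku1] Y. Kubota, *The relative Mishchenko–Fomenko higher index and almost flat bundles I: The relative Mishchenko–Fomenko index*, arXiv, 2018.
- [Ku2] Y. Kubota, *The relative Mishchenko–Fomenko higher index and almost flat bundles II: Almost flat index pairing*, J. Noncommut. Geom. 16 (2022).
- [La] V. Lafforgue, *K-théorie bivariante pour les algèbres de Banach et conjecture de Baum–Connes*, Invent. Math. 149 (2002).
- [MWXYZ1] Q. Ma, J. Wang, Z. Xie, G. Yu, B. Zhu, *Gromov's simplicial volume vanishing conjecture for positive scalar curvature*, arXiv:2606.29135.
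- [MWXYZ2] Q. Ma, J. Wang, Z. Xie, G. Yu, B. Zhu, *Positive scalar curvature and higher $\widehat A$-genera*, arXiv:2612.11678.
- [MY] I. Mineyev, G. Yu, *The Baum–Connes conjecture for hyperbolic groups*, Invent. Math. 149 (2002).
- [OA1] OpenAI, *A torsion-free counterexample to reduced Baum–Connes injectivity*, preprint, 2026.
- [OA2] OpenAI, *Failure of rational injectivity for maximal coarse assembly*, preprint, 2026.
- [Ol] Y. Ollivier, *On a small cancellation theorem of Gromov*, Bull. Belg. Math. Soc. 13 (2006).
- [Os1] D. Osin, *Small cancellations over relatively hyperbolic groups and embedding theorems*, Ann. of Math. 172 (2010).
- [Os2] D. Osin, *Acylindrically hyperbolic groups*, Trans. AMS 368 (2016).
- [OW] Y. Ollivier, D. Wise, *Kazhdan groups with infinite outer automorphism group*, Trans. AMS 359 (2007).
- [STY] G. Skandalis, J.-L. Tu, G. Yu, *The coarse Baum–Connes conjecture and groupoids*, Topology 41 (2002).
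- [TXY] G. Tian, Z. Xie, G. Yu, *Strong relative Novikov conjecture for coarsely embeddable groups*, arXiv:2310.00379.
- [Wi] R. Willett, *An Atiyah–Segal homomorphism for approximate representations of infinite groups, and almost multiplicative ucp maps*, arXiv:2610.24252.
- [WXY] J. Wang, Z. Xie, G. Yu, *$l^1$-higher index, $l^1$-higher rho invariant and cyclic cohomology*, arXiv:2206.09913.
- [Ze] R. Zeidler, *Band width estimates via the Dirac operator*, J. Differential Geom. 122 (2022).
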